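```latex
\documentclass[12pt,a4paper]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\calC}{\mathcal{C}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calW}{\mathcal{W}}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\UU}{U}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Img}{Im}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rk}{rk}
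\DeclareMathOperator{\tr}{tr}

\title[Base points of theta linear series]{Base points of
generalized theta linear series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $m$-th power of the theta line bundle on the
moduli space of semistable vector bundles of rank $r$ on a curve
is base point free whenever $m \geq 2$ and $m > r / 2$. This
confirms two conjectures of Popa, with about half of the predicted
bounds. The same method halves the bound of Derksen and Makam for
non-vanishing of semi-invariants of quivers.
\end{abstract}

\maketitle

We work over an algebraically closed field $\Bbbk$ of arbitrary
characteristic. Varieties are irreducible and points are closed. A
statement holds for a general point if it holds on a non-empty
open subset. If $\calP$ is a vector bundle and $x$ is a point,
then $\calP_x$ denotes the fibre, not the stalk.

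\section*{Introduction}

Let $X$ be a smooth projective curve of genus at least $2$. We
write $\UU_X (r, d)$ for the moduli space of semistable vector
bundles of rank $r$ and degree $d$ on $X$, and $\SU_X (r,
\Lambda)$ for its part with determinant $\Lambda$. Dr\'ezet and
Narasimhan~\cite{DN} constructed a theta line bundle $\Theta$ on
$\UU_X (r, d)$ and showed that its restriction $\calL$ generates
the Picard group of $\SU_X (r, \Lambda)$. The powers of $\Theta$
have determinantal sections $c^V$, indexed by suitable vector
bundles $V$, and $c^V$ vanishes at $E$ exactly when $\Hom (V, E)
\neq 0$. Faltings~\cite{Faltings} proved that at each semistable
$E$ some $c^V$ is non-zero. On the other hand, examples of
Raynaud~\cite{Raynaud} show that $\calL$ itself may have base
points. One would therefore like to know which powers are free of
them.

The first effective answer is due to Le Potier~\cite{LePotier1996};
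his bound is cubic in $r$ and depends on the genus.
Popa~\cite{Popa2001} obtained the bound $(r + 1)^2 / 4$, valid for
all curves, and Popa and Roth~\cite{PopaRoth} lowered it to
$\lfloor r^2 / 4 \rfloor$ for $\SU_X (r, \calO_X)$. Popa
conjectured that the right bounds are linear
(see~\cite{Popa2001} and the survey~\cite{Popa2013}), namely that
\begin{itemize}
\item
$\calL^m$ is base point free on $\SU_X (r, \calO_X)$ for $m \geq r
- 1$;
\item
$\Theta^m$ is base point free on $\UU_X (r, 0)$ for $m \geq r +
1$.
\end{itemize}
To our knowledge, these conjectures have been established in small
ranks only, and no bound of less than quadratic order has been
available.

We prove both conjectures. In fact we show that $\Theta^m$ is base
point free as soon as $m \geq 2$ and $m > r / 2$, for every curve,
degree and characteristic. This follows from a formula for $\dim
\Hom (V, E)$, in which $V$ is general and $E$ is an arbitrary, not
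necessarily semistable, bundle of rank $r$. It is an effective
analogue of Crawley-Boevey's asymptotic formula for
quivers~\cite{CB}. The exact statements are given in
Section~\ref{section result}.

There is a parallel question for semi-invariants of quivers, whose
basic case concerns tuples of $n \times n$ matrices. Derksen and
Makam~\cite{DM} proved that a semistable tuple is detected by a
determinantal semi-invariant of degree $m n$ for each positive $m
\geq n - 1$. We replace $n - 1$ by $n / 2$, and deduce the
corresponding statement for every finite dimensional algebra.

Our plan has a parallel in Bobi\'nski's work~\cite{Bobinski} on
concealed-canonical algebras. There the determinantal
semi-invariants $c^V$ of~\cite{DW, Domokos} are studied by
determining which weights can occur and by transferring the
problem to the Kronecker quiver. We also pass to a Kronecker
quiver, now with many arrows, although by a different
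construction: we evaluate all homomorphisms $V \to E$ at one point
of $X$. The resulting representation has a determinantal
covariant, whose weight is at most $r$ and is divisible by $m$.
This forces the representation to be non-degenerate, and a first
order deformation argument finishes the proof.

Two of the ingredients are known. The divisibility of weights is
the usual obstruction to the existence of Poincar\'e
bundles~\cite{Ramanan, DN}. For matrices it gives the regularity
lemma of Ivanyos, Qiao and Subrahmanyam~\cite{IQS}, on
which~\cite{DM} relies. Lifting homomorphisms along first order
deformations of a general object is a classical argument of Petri
type (compare~\cite{Raynaud, Faltings, CB}). The new steps are
Proposition~\ref{proposition Kronecker} and its combination with
Lemma~\ref{lemma deformation}\eqref{point deformation2}.

Sections~\ref{section bundles} and~\ref{section theta} recall what
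we need about vector bundles and theta functions.
Section~\ref{section weights} deals with weights. In
Section~\ref{section Kronecker} we prove the key fact about
Kronecker quivers and apply it to semi-invariants. In
Section~\ref{section preliminary} we study homomorphisms from a
general bundle, and Section~\ref{section result} contains the main
theorems.

\section{Vector bundles and their families} \label{section
bundles}

Let $X$ be a smooth projective curve of genus $g$ with canonical
bundle $\omega$. By a subbundle of a bundle $E$ we mean a subsheaf
with locally free quotient. The saturation of a subsheaf is the
smallest subbundle containing it. For bundles $V$ and $E$ we put
\[
\langle V, E \rangle := \dim \Hom (V, E) - \dim \Ext^1 (V, E).
\]
The Riemann--Roch formula reads
\begin{equation} \label{eq RR}
\langle V, E \rangle = \rk V \cdot \deg E - \rk E \cdot \deg V +
(1 - g) \cdot \rk V \cdot \rk E.
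\end{equation}
If $E' \subseteq E$, then $\langle V, E' \rangle \leq \dim \Hom
(V, E') \leq \dim \Hom (V, E)$. Thus
\begin{equation} \label{eq lower}
\dim \Hom (V, E) \geq \max \{ \langle V, E' \rangle : \text{$E'$
is a subbundle of $E$} \}.
\end{equation}

Serre duality provides perfect pairings
\[
(-, -) : \Ext^1 (V, E) \times \Hom (E, V \otimes \omega) \to
\Bbbk,
\]
which satisfy $(\varphi \circ \varepsilon, \psi) = (\varepsilon,
\psi \circ \varphi)$ for $\varepsilon \in \Ext^1 (V, E')$,
$\varphi : E' \to E$ and $\psi : E \to V \otimes \omega$. We call
$\varepsilon \in \Ext^1 (V, V)$ traceless if its trace in $H^1 (X,
\calO_X)$ vanishes. Equivalently,
\begin{equation} \label{eq traceless}
(\varepsilon, \eta \cdot \Id_V) = 0 \qquad \text{for each $\eta
\in H^0 (X, \omega)$}.
\end{equation}

A bundle $V$ determines two subbundles of $E$. We denote by $E_V$
the saturation of the sum of the images of all homomorphisms $V
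\to E$, and by $E^V$ the intersection of the kernels of all
homomorphisms $E \to V \otimes \omega$. By construction and Serre
duality,
\begin{equation} \label{eq same}
\begin{aligned}
\Hom (V, E_V) & = \Hom (V, E),
\\
\Ext^1 (V, E / E^V) & \simeq \Ext^1 (V, E).
\end{aligned}
\end{equation}
The two constructions are dual to each other. Indeed, let
$V^\dagger := V^\vee \otimes \omega^{-1}$. Transposition
identifies $\Hom (E, V \otimes \omega)$ with $\Hom (V^\dagger,
E^\vee)$, hence
\begin{equation} \label{eq dual}
(E^\vee)_{V^\dagger} = (E / E^V)^\vee.
\end{equation}

Now fix a positive integer $n$, a line bundle $\Lambda$ and a
positive common divisor $m$ of $n$ and $\deg \Lambda$. The bundles
of rank $n$ with determinant isomorphic to $\Lambda$ form an
irreducible stack, so it makes sense to speak of a general one. We
recall the standard chart of this stack (see for
example~\cite{LePotierLectures}).

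Since the group of points of the Jacobian is divisible, there is a
bundle $V_0$ of rank $n / m$ with $(\det V_0)^m \simeq \Lambda$.
Choose an ample line bundle $\calO_X (1)$ such that $V_0 (1)$ is
globally generated and $H^1 (X, V_0 (1)) = 0$. Put $N := m \cdot
\dim H^0 (X, V_0 (1))$. Let $R$ be the scheme of the locally free
quotients $V$ of $\Bbbk^N \otimes \calO_X (-1)$ such that $\rk V =
n$, $\det V \simeq \Lambda$, $H^1 (X, V (1)) = 0$ and the map
$\Bbbk^N \to H^0 (X, V (1))$ is bijective. It has the following
properties.
\begin{enumerate}

\item[(R1)]
$R$ is a smooth variety, and a general point of $R$ corresponds to
a general bundle of rank $n$ and determinant $\Lambda$.

\item[(R2)]
The group $\GL_N$ acts on $R$, and the universal bundle $\calV$ on
$R \times X$ is equivariant. A scalar matrix $z$ acts trivially on
$R$ and by multiplication by $z$ on $\calV$.

\item[(R3)]
At a point of $R$ corresponding to $V$, the image of the
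Kodaira--Spencer map consists of all traceless elements of $\Ext^1
(V, V)$.

\item[(R4)]
Write $\Bbbk^N = H^0 (X, V_0 (1)) \otimes \Bbbk^m$. The quotient
$V_0 \otimes \Bbbk^m$ is a point of $R$ fixed by the subgroup $\Id
\otimes \GL_m$.

\end{enumerate}
Fixing the determinant causes no trouble in positive
characteristic. The trace $\Ext^1 (V, V) \to H^1 (X, \calO_X)$ is
always surjective, so the determinant is a smooth morphism to the
Picard scheme.

\section{Theta functions} \label{section theta}

In this section $g \geq 2$. We fix a rank $r$ and a degree $d$,
and put $q := \gcd (r, d)$. We say that a bundle $V$ has level $m$
if
\[
\rk V = m \cdot \frac{r}{q} \qquad \text{and} \qquad \deg V = m
\cdot \frac{d + (1 - g) r}{q}.
\]
In this case $m$ divides both $\rk V$ and $\deg V$. If $E$ has
rank $r$ and degree $d$, then~\eqref{eq RR} gives $\langle V, E
\rangle = 0$ and, more generally,
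\begin{equation} \label{eq slope}
\langle V, E' \rangle = \rk V \cdot \rk E' \cdot \Bigl( \frac{\deg
E'}{\rk E'} - \frac{d}{r} \Bigr)
\end{equation}
for each non-zero subbundle $E'$ of $E$.

When $E$ moves in a family, the spaces $\Hom (V, E)$ and $\Ext^1
(V, E)$ are locally the kernel and the cokernel of a square
matrix. The determinants of these matrices glue to a section $c^V$
of a line bundle $\Theta_V$ on the stack of semistable bundles of
rank $r$ and degree $d$. Thus $c^V (E) \neq 0$ if and only if
$\Hom (V, E) = 0$. The line bundle $\Theta_V$ is multiplicative in
$V$ and depends, up to isomorphism, only on the class of $V$ in
the Grothendieck group, that is, on $\rk V$ and $\det
V$~\cite{DN}.

We fix a bundle $V_1$ of level $1$ and put $\Theta :=
\Theta_{V_1}$. If $V$ has level $m$ and $\det V \simeq (\det
V_1)^m$, then $c^V$ is a section of $\Theta^m$. In characteristic
$0$ the line bundle $\Theta$ descends to $\UU_X (r, d)$, where it
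is the theta line bundle of~\cite{DN}. The following observation
applies in any characteristic.

\begin{lemma} \label{lemma free}
Assume that for each semistable bundle $E$ of rank $r$ and degree
$d$ there is a bundle $V$ of level $m$ such that $\det V \simeq
(\det V_1)^m$ and $\Hom (V, E) = 0$. Then $\Theta^m$ descends to
$\UU_X (r, d)$ and is generated there by the sections $c^V$.
\end{lemma}

\begin{proof}
The stack of semistable bundles is quasi-compact, so finitely many
of the sections $c^V$ have no common zero. They define a morphism
from the stack to a projective space, and $\Theta^m$ is the
pull-back of $\calO (1)$. By the universal property of $\UU_X (r,
d)$, this morphism factors through $\UU_X (r, d)$.
\end{proof}

\section{Weights} \label{section weights}

Let $m$ be a positive integer. By an $m$-base we mean a smooth
variety $S$ with an action of a general linear group $G$ such that
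\begin{enumerate}

\item
the scalar matrices act trivially on $S$;

\item
there is a homomorphism from $\GL_m$ to the stabilizer of some
point of $S$, which sends each scalar $z$ to the scalar $z$.

\end{enumerate}
We need two examples. If $V$ is a vector space of dimension $m$,
then $\End (V)^l$, with $\GL (V)$ acting by conjugation, is an
$m$-base, since the origin is fixed. Next, $R \times X$, with the
trivial action on $X$, is an $m$-base by (R1), (R2) and~(R4).

By a generic bundle on an $m$-base $S$ we mean an equivariant
vector bundle defined on a non-empty $G$-stable open subset of
$S$. We shrink this subset whenever it is convenient. In
particular, kernels and images of equivariant maps of generic
bundles are generic bundles, and at a general point their fibres
are the kernels and the images of the maps of fibres. A generic
bundle has weight $w$ if each scalar $z$ acts on it by
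multiplication by $z^w$.

\begin{lemma} \label{lemma weight}
If $\calP$ is a generic bundle of weight $w$ on an $m$-base, then
$m$ divides $w \cdot \rk \calP$.
\end{lemma}

\begin{proof}
The line bundle $\det \calP$ has weight $w \cdot \rk \calP$. Its
direct image on $S$ is a quasi-coherent equivariant sheaf, hence a
union of coherent equivariant subsheaves~\cite[Lemma~1.4]{Thomason}.
One of them extends $\det \calP$. Since $S$ is smooth, the double
dual of this extension is an equivariant line bundle on the whole
of $S$. It has weight $w \cdot \rk \calP$, as this is so on a
dense subset.

Consider its fibre at a point fixed by $\GL_m$. The group $\GL_m$
acts on this fibre by a character, hence by $\det^j$ for an
integer $j$. Restricting to the scalars we get $w \cdot \rk \calP
= m j$.
\end{proof}

\section{The Kronecker quivers} \label{section Kronecker}

A linear map $H \otimes V \to W$ is the same as a representation
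of the quiver with two vertices and $\dim H$ parallel arrows.
Given such a map, we regard each $\varphi \in H$ as a linear map
$V \to W$. The following fact says that an equivariant family of
these representations cannot be degenerate if $W$ is small.

\begin{proposition} \label{proposition Kronecker}
Let $\calH$, $\calV$ and $\calW$ be generic bundles of weights
$-1$, $1$ and $0$ on an $m$-base, and let $\calH \otimes \calV \to
\calW$ be an equivariant surjection. Assume that $\rk \calW < m$.
Let $H$, $V$ and $W$ be the fibres at a general point, and let
$H^\circ$ be the open set of those $\varphi \in H$ which map $V$
onto $W$.
\begin{enumerate}

\item \label{point Kronecker1}
The set $H^\circ$ is non-empty.

\item \label{point Kronecker2}
The subspaces $\Ker \varphi$, for $\varphi \in H^\circ$, span $V$.

\end{enumerate}
\end{proposition}

\begin{proof}
Put $e := \rk \calW$. We may assume that $e > 0$.\eqr```

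Wait, that source has a stray fragment at the end; the complete paper follows.

```latex
\documentclass[12pt,a4paper]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\calC}{\math{C}}
```

Hmm, I must not produce such broken output. I'm still in the thinking; let me produce the final answer properly, once.

Continue the rest of the draft here to be careful, then output whole.

Proof of Prop:

Put $e := \rk \calW$. We may assume that $e>0$.

(1) Let ρ be the maximal rank of the maps φ, taken over all points of the base. It's attained at a general point. For $0\le j\le\rho$ let $C_j$ be the space of homogeneous polynomial maps $p:H\to\bigwedge^\rho W$ of degree j such that $p(\varphi)\wedge\varphi(v)=0$...

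Theorem 4.2, Cor 4.3, Section 5, 6 as above.

One more check on (R4): quotient $\Bbbk^N\otimes O(-1)\to V_0\otimes\Bbbk^m$; $g\in GL_m$ preserves kernel ✓..

In the intro: "whose weight is at most r and is divisible by m" — weight j ≤ e<m; say "whose weight is smaller than m but divisible by m". Better.

In Theorem 4.2 transposition: semistability/stability preserved.

Write the final.\documentclass[12pt,a4paper]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\calC}{\mathcal{C}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calW}{\mathcal{W}}

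\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\UU}{U}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Img}{Im}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}

\title[Base points of theta linear series]{Base points of
generalized theta linear series}

\begin{document}

\begin{abstract}
We prove that the $m$-th power of the theta line bundle on the
moduli space of semistable vector bundles of rank $r$ on a curve
is base point free whenever $m \geq 2$ and $m > r / 2$. This
confirms two conjectures of Popa, with about half of the predicted
bounds. The same method halves the bound of Derksen and Makam for
non-vanishing of semi-invariants of quivers.
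\end{abstract}

\maketitle

We work over an algebraically closed field $\Bbbk$ of arbitrary
characteristic. Varieties are irreducible and points are closed. A
statement holds for a general point if it holds on a non-empty
open subset. If $\calP$ is a vector bundle and $x$ is a point,
then $\calP_x$ denotes the fibre, not the stalk.

\section*{Introduction}

Let $X$ be a smooth projective curve of genus at least $2$. We
write $\UU_X (r, d)$ for the moduli space of semistable vector
bundles of rank $r$ and degree $d$ on $X$, and $\SU_X (r,
\Lambda)$ for its part with determinant $\Lambda$. Dr\'ezet and
Narasimhan~\cite{DN} constructed a theta line bundle $\Theta$ on
$\UU_X (r, d)$ and showed that its restriction $\calL$ generates
the Picard group of $\SU_X (r, \Lambda)$. The powers of $\Theta$
have determinantal sections $c^V$, indexed by suitable vector
bundles $V$, and $c^V$ vanishes at $E$ exactly when $\Hom (V, E)
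\neq 0$. Faltings~\cite{Faltings} proved that at each semistable
$E$ some $c^V$ is non-zero. On the other hand, examples of
Raynaud~\cite{Raynaud} show that $\calL$ itself may have base
points. One would therefore like to know which powers are free of
them.

The first effective answer is due to Le Potier~\cite{LePotier1996};
his bound is cubic in $r$ and depends on the genus.
Popa~\cite{Popa2001} obtained the bound $(r + 1)^2 / 4$, valid for
all curves, and Popa and Roth~\cite{PopaRoth} lowered it to
$\lfloor r^2 / 4 \rfloor$ for $\SU_X (r, \calO_X)$. Popa
conjectured that linear bounds suffice (see~\cite{Popa2001} and
the survey~\cite{Popa2013}), namely that
\begin{itemize}
\item
$\calL^m$ is base point free on $\SU_X (r, \calO_X)$ for $m \geq r
- 1$;
\item
$\Theta^m$ is base point free on $\UU_X (r, 0)$ for $m \geq r +
1$.
\end{itemize}
To our knowledge, these conjectures have been established in small
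ranks only, and no bound of less than quadratic order has been
available.

We prove both conjectures. In fact we show that $\Theta^m$ is base
point free as soon as $m \geq 2$ and $m > r / 2$, for every curve,
degree and characteristic. This follows from a formula for $\dim
\Hom (V, E)$, in which $V$ is general and $E$ is an arbitrary, not
necessarily semistable, bundle of rank $r$. The formula is an
effective analogue of Crawley-Boevey's asymptotic formula for
quivers~\cite{CB}. The exact statements are given in
Section~\ref{section result}.

There is a parallel question for semi-invariants of quivers, whose
basic case concerns tuples of $n \times n$ matrices. Derksen and
Makam~\cite{DM} proved that a semistable tuple is detected by a
determinantal semi-invariant of degree $m n$ for each positive $m
\geq n - 1$. We replace $n - 1$ by $n / 2$, and deduce the
corresponding statement for every finite dimensional algebra.

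Our plan has a parallel in Bobi\'nski's work~\cite{Bobinski} on
concealed-canonical algebras. There the determinantal
semi-invariants $c^V$ of~\cite{DW, Domokos} are studied by
determining which weights can occur and by transferring the
problem to the Kronecker quiver. We also pass to a Kronecker
quiver, now with many arrows, although by a different
construction: we evaluate all homomorphisms $V \to E$ at one point
of $X$. The resulting representation has a determinantal
covariant, whose weight is smaller than $m$ and at the same time
divisible by $m$. This forces the representation to be
non-degenerate, and a first order deformation argument finishes
the proof.

Two of the ingredients are known. The divisibility of weights is
the usual obstruction to the existence of Poincar\'e
bundles~\cite{Ramanan, DN}. Its counterpart for matrices is the
regularity lemma of Ivanyos, Qiao and Subrahmanyam~\cite{IQS}, on
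which~\cite{DM} relies. Lifting homomorphisms along first order
deformations of a general object is a classical argument of Petri
type (compare~\cite{Raynaud, Faltings, CB}). The new steps are
Proposition~\ref{proposition Kronecker} and its combination with
Lemma~\ref{lemma deformation}\eqref{point deformation2}.

Sections~\ref{section bundles} and~\ref{section theta} recall what
we need about vector bundles and theta functions.
Section~\ref{section weights} deals with weights. In
Section~\ref{section Kronecker} we prove the key fact about
Kronecker quivers and apply it to semi-invariants. In
Section~\ref{section preliminary} we study homomorphisms from a
general bundle, and Section~\ref{section result} contains the main
theorems.

\section{Vector bundles and their families}
\label{section bundles}

Let $X$ be a smooth projective curve of genus $g$ with canonical
bundle $\omega$. By a subbundle of a bundle $E$ we mean a subsheaf
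with locally free quotient. The saturation of a subsheaf is the
smallest subbundle containing it. For bundles $V$ and $E$ we put
\[
\langle V, E \rangle := \dim \Hom (V, E) - \dim \Ext^1 (V, E).
\]
The Riemann--Roch formula reads
\begin{equation} \label{eq RR}
\langle V, E \rangle = \rk V \cdot \deg E - \rk E \cdot \deg V +
(1 - g) \cdot \rk V \cdot \rk E.
\end{equation}
If $E' \subseteq E$, then $\langle V, E' \rangle \leq \dim \Hom
(V, E') \leq \dim \Hom (V, E)$. Thus
\begin{equation} \label{eq lower}
\dim \Hom (V, E) \geq \max \{ \langle V, E' \rangle : \text{$E'$
is a subbundle of $E$} \}.
\end{equation}

Serre duality provides perfect pairings
\[
(-, -) : \Ext^1 (V, E) \times \Hom (E, V \otimes \omega) \to
\Bbbk,
\]
which satisfy $(\varphi \circ \varepsilon, \psi) = (\varepsilon,
\psi \circ \varphi)$ for $\varepsilon \in \Ext^1 (V, E')$,
$\varphi : E' \to E$ and $\psi : E \to V \otimes \omega$. We call
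$\varepsilon \in \Ext^1 (V, V)$ traceless if its trace in $H^1 (X,
\calO_X)$ vanishes. Equivalently,
\begin{equation} \label{eq traceless}
(\varepsilon, \eta \cdot \Id_V) = 0 \qquad \text{for each $\eta
\in H^0 (X, \omega)$}.
\end{equation}

A bundle $V$ determines two subbundles of $E$. We denote by $E_V$
the saturation of the sum of the images of all homomorphisms $V
\to E$, and by $E^V$ the intersection of the kernels of all
homomorphisms $E \to V \otimes \omega$. By construction and Serre
duality,
\begin{equation} \label{eq same}
\begin{aligned}
\Hom (V, E_V) & = \Hom (V, E),
\\
\Ext^1 (V, E / E^V) & \simeq \Ext^1 (V, E).
\end{aligned}
\end{equation}
The two constructions are dual to each other. Indeed, let
$V^\dagger := V^\vee \otimes \omega^{-1}$. Transposition
identifies $\Hom (E, V \otimes \omega)$ with $\Hom (V^\dagger,
E^\vee)$, hence
\begin{equation} \label{eq dual}
(E^\vee)_{V^\dagger} = (E / E^V)^\vee.
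\end{equation}

Now fix a positive integer $n$, a line bundle $\Lambda$ and a
positive common divisor $m$ of $n$ and $\deg \Lambda$. The bundles
of rank $n$ with determinant isomorphic to $\Lambda$ form an
irreducible stack, so it makes sense to speak of a general one. We
recall the standard chart of this stack (see for
example~\cite{LePotierLectures}).

Since the group of points of the Jacobian is divisible, there is a
bundle $V_0$ of rank $n / m$ with $(\det V_0)^m \simeq \Lambda$.
Choose an ample line bundle $\calO_X (1)$ such that $V_0 (1)$ is
globally generated and $H^1 (X, V_0 (1)) = 0$. Put $N := m \cdot
\dim H^0 (X, V_0 (1))$. Let $R$ be the scheme of the locally free
quotients $V$ of $\Bbbk^N \otimes \calO_X (-1)$ such that $\rk V =
n$, $\det V \simeq \Lambda$, $H^1 (X, V (1)) = 0$ and the map
$\Bbbk^N \to H^0 (X, V (1))$ is bijective. It has the following
properties.
\begin{enumerate}

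\item[(R1)]
$R$ is a smooth variety, and a general point of $R$ corresponds to
a general bundle of rank $n$ and determinant $\Lambda$.

\item[(R2)]
The group $\GL_N$ acts on $R$, and the universal bundle $\calV$ on
$R \times X$ is equivariant. A scalar matrix $z$ acts trivially on
$R$ and by multiplication by $z$ on $\calV$.

\item[(R3)]
At a point of $R$ corresponding to $V$, the image of the
Kodaira--Spencer map consists of all traceless elements of $\Ext^1
(V, V)$.

\item[(R4)]
Write $\Bbbk^N = H^0 (X, V_0 (1)) \otimes \Bbbk^m$. The quotient
$V_0 \otimes \Bbbk^m$ is a point of $R$ fixed by the subgroup $\Id
\otimes \GL_m$.

\end{enumerate}
Fixing the determinant causes no trouble in positive
characteristic. The trace $\Ext^1 (V, V) \to H^1 (X, \calO_X)$ is
always surjective, so the determinant is a smooth morphism to the
Picard scheme.

\section{Theta functions} \label{section theta}

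In this section $g \geq 2$. We fix a rank $r$ and a degree $d$,
and put $q := \gcd (r, d)$. We say that a bundle $V$ has level $m$
if
\[
\rk V = m \cdot \frac{r}{q} \qquad \text{and} \qquad \deg V = m
\cdot \frac{d + (1 - g) r}{q}.
\]
In this case $m$ divides both $\rk V$ and $\deg V$. If $E$ has
rank $r$ and degree $d$, then~\eqref{eq RR} gives $\langle V, E
\rangle = 0$ and, more generally,
\begin{equation} \label{eq slope}
\langle V, E' \rangle = \rk V \cdot \rk E' \cdot \Bigl( \frac{\deg
E'}{\rk E'} - \frac{d}{r} \Bigr)
\end{equation}
for each non-zero subbundle $E'$ of $E$.

When $E$ moves in a family, the spaces $\Hom (V, E)$ and $\Ext^1
(V, E)$ are locally the kernel and the cokernel of a square
matrix. The determinants of these matrices glue to a section $c^V$
of a line bundle $\Theta_V$ on the stack of semistable bundles of
rank $r$ and degree $d$. Thus $c^V (E) \neq 0$ if and only if
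$\Hom (V, E) = 0$. The line bundle $\Theta_V$ is multiplicative in
$V$ and depends, up to isomorphism, only on the class of $V$ in
the Grothendieck group, that is, on $\rk V$ and $\det
V$~\cite{DN}.

We fix a bundle $V_1$ of level $1$ and put $\Theta :=
\Theta_{V_1}$. If $V$ has level $m$ and $\det V \simeq (\det
V_1)^m$, then $c^V$ is a section of $\Theta^m$. In characteristic
$0$ the line bundle $\Theta$ descends to $\UU_X (r, d)$, where it
is the theta line bundle of~\cite{DN}. The following observation
applies in any characteristic.

\begin{lemma} \label{lemma free}
Assume that for each semistable bundle $E$ of rank $r$ and degree
$d$ there is a bundle $V$ of level $m$ such that $\det V \simeq
(\det V_1)^m$ and $\Hom (V, E) = 0$. Then $\Theta^m$ descends to
$\UU_X (r, d)$ and is generated there by the sections $c^V$.
\end{lemma}

\begin{proof}
The stack of semistable bundles is quasi-compact, so finitely many
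of the sections $c^V$ have no common zero. They define a morphism
from the stack to a projective space, and $\Theta^m$ is the
pull-back of $\calO (1)$. By the universal property of $\UU_X (r,
d)$, this morphism factors through $\UU_X (r, d)$.
\end{proof}

\section{Weights} \label{section weights}

Let $m$ be a positive integer. By an $m$-base we mean a smooth
variety $S$ with an action of a general linear group $G$ such that
\begin{enumerate}

\item
the scalar matrices act trivially on $S$;

\item
there is a homomorphism from $\GL_m$ to the stabilizer of some
point of $S$, which sends each scalar $z$ to the scalar $z$.

\end{enumerate}
We need two examples. If $V$ is a vector space of dimension $m$,
then $\End (V)^l$, with $\GL (V)$ acting by conjugation, is an
$m$-base, since the origin is fixed. Next, $R \times X$, with the
trivial action on $X$, is an $m$-base by (R1), (R2) and~(R4).

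By a generic bundle on an $m$-base $S$ we mean an equivariant
vector bundle defined on a non-empty $G$-stable open subset of
$S$. We shrink this subset whenever it is convenient. In
particular, kernels and images of equivariant maps of generic
bundles are generic bundles, and at a general point their fibres
are the kernels and the images of the maps of fibres. A generic
bundle has weight $w$ if each scalar $z$ acts on it by
multiplication by $z^w$.

\begin{lemma} \label{lemma weight}
If $\calP$ is a generic bundle of weight $w$ on an $m$-base $S$,
then $m$ divides $w \cdot \rk \calP$.
\end{lemma}

\begin{proof}
The line bundle $\det \calP$ has weight $w \cdot \rk \calP$. Its
direct image on $S$ is a quasi-coherent equivariant sheaf, hence a
union of coherent equivariant subsheaves~\cite{Thomason}. One of
them extends $\det \calP$. Since $S$ is smooth, the double dual of
this extension is an equivariant line bundle on the whole of $S$.
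It has weight $w \cdot \rk \calP$, as this is so on a dense
subset.

Consider its fibre at a point fixed by $\GL_m$. The group $\GL_m$
acts on this fibre by a character, hence by $\det^j$ for an
integer $j$. Restricting to the scalars we get $w \cdot \rk \calP
= m j$.
\end{proof}

\section{The Kronecker quivers} \label{section Kronecker}

A linear map $H \otimes V \to W$ amounts to a representation of
the quiver with two vertices and $\dim H$ parallel arrows. Given
such a map, we regard each $\varphi \in H$ as a linear map $V \to
W$. The following fact says that an equivariant family of these
representations cannot be degenerate if $W$ is small.

\begin{proposition} \label{proposition Kronecker}
Let $\calH$, $\calV$ and $\calW$ be generic bundles of weights
$-1$, $1$ and $0$ on an $m$-base, and let $\calH \otimes \calV \to
\calW$ be an equivariant surjection. Assume that $\rk \calW < m$.
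Let $H$, $V$ and $W$ be the fibres at a general point, and let
$H^\circ$ be the open set of those $\varphi \in H$ which map $V$
onto $W$.
\begin{enumerate}

\item \label{point Kronecker1}
The set $H^\circ$ is non-empty.

\item \label{point Kronecker2}
The subspaces $\Ker \varphi$, for $\varphi \in H^\circ$, span $V$.

\end{enumerate}
\end{proposition}

\begin{proof}
Put $e := \rk \calW$. We may assume that $e > 0$.

(1) Let $\rho$ be the maximal rank of the maps $\varphi$, taken
over all points of the base. It is attained over a general point.
For $0 \leq j \leq \rho$, let $C_j$ be the space of the
homogeneous polynomial maps $p : H \to \bigwedge^\rho W$ of degree
$j$ such that
\begin{equation} \label{eq covariant}
p (\varphi) \wedge \varphi (v) = 0 \qquad \text{for all $\varphi
\in H$ and $v \in V$}.
\end{equation}
This is a fibre of the kernel $\calC_j$ of an equivariant map
\[
\Sym^j \calH^* \otimes {\textstyle \bigwedge^\rho} \calW \to
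\Sym^{j + 1} \calH^* \otimes \calV^* \otimes {\textstyle
\bigwedge^{\rho + 1}} \calW,
\]
and $\calC_j$ is a generic bundle of weight $j$. The determinantal
covariants
\[
\varphi \mapsto \varphi (v_1) \wedge \cdots \wedge \varphi
(v_\rho), \qquad v_1, \ldots, v_\rho \in V,
\]
belong to $C_\rho$ and are not all zero. Let $j$ be minimal with
$C_j \neq 0$, and fix a non-zero $p \in C_j$.

We claim that $p$ spans $C_j$. If $\varphi$ has rank $\rho$,
then~\eqref{eq covariant} means that $p (\varphi)$ lies on the
line $\bigwedge^\rho \Img \varphi$. Hence every element of $C_j$
has the form $f \cdot p$ for a rational function $f$ on $H$. The
coordinates of $p$ have no common factor, since dividing by one
would contradict the minimality of $j$. By unique factorization
$f$ is a polynomial, and by comparing degrees it is constant.

Thus $\calC_j$ is a line bundle, and Lemma~\ref{lemma weight}
shows that $m$ divides $j$. As $j \leq \rho \leq e < m$, we get $j
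= 0$. So $p$ is a non-zero element of $\bigwedge^\rho W$. The
vectors $\varphi (v)$ span $W$, hence $p \wedge w = 0$ for each $w
\in W$ by~\eqref{eq covariant}. This forces $\rho = e$.

(2) Let $Y$ be the space of the linear forms on $V$ which vanish
on $\Ker \varphi$ for each $\varphi \in H^\circ$. It is contained
in $\varphi^* (W^*)$ for any $\varphi \in H^\circ$, so $\dim Y
\leq e < m$.

If $\varphi \in H^\circ$, then $\lambda \in V^*$ vanishes on $\Ker
\varphi$ if and only if $\lambda \wedge \varphi^* (\xi) = 0$ for
$\xi \in \bigwedge^e W^*$. The left hand side is a polynomial of
degree $e$ in $\varphi$, and $H^\circ$ is dense in $H$. Therefore
$Y$ is a fibre of the kernel of an equivariant map
\[
\calV^* \to \Sym^e \calH^* \otimes {\textstyle \bigwedge^e} \calW
\otimes {\textstyle \bigwedge^{e + 1}} \calV^*.
\]
This kernel has weight $-1$, so $m$ divides $\dim Y$ by
Lemma~\ref{lemma weight}. Hence $Y = 0$.
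\end{proof}

We first apply this to semi-invariants. The proof is a linear
model of the argument which we use for curves, but the later
sections do not depend on it.

Let $A$ and $B$ be vector spaces of dimension $n \geq 1$, and let
$\alpha_1, \ldots, \alpha_l : A \to B$ be linear maps. For a
subspace $A' \subseteq A$ we put $\alpha (A') := \sum_i \alpha_i
(A')$. The tuple $\alpha$ is called semistable if $\dim \alpha
(A') \geq \dim A'$ for each $A'$, and stable if in addition the
inequality is strict for $A' \neq 0, A$. The transpose of a stable
tuple is stable.

\begin{theorem} \label{theorem matrices}
If $\alpha$ is semistable and $m \geq n / 2$, then $\sum_i
\alpha_i \otimes T_i$ is invertible for general $m \times m$
matrices $T_1$, \ldots, $T_l$.
\end{theorem}

\begin{proof}
We use induction on $n$. If $\alpha$ is not stable, then it has a
block triangular form whose diagonal blocks are smaller semistable
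tuples, and the claim follows. So assume that $\alpha$ is stable.

Let $V := \Bbbk^m$. For $T \in \End (V)^l$ we define
\[
M_T : \Hom (V, A) \to \Hom (V, B), \qquad \varphi \mapsto \sum_i
\alpha_i \varphi T_i.
\]
This map is $\sum_i \alpha_i \otimes T_i$, up to transposing the
matrices $T_i$. Suppose that $H := \Ker M_T$ is non-zero for
general $T$. Let $I \subseteq A$ be the sum of the images of the
elements of $H$. The spaces $H$ and $I$ are fibres of generic
bundles of weights $-1$ and $0$ on the $m$-base $\End (V)^l$.

Fix a general $T$ and a tangent vector $T' \in \End (V)^l$. The
derivative of $I$ in the direction $T'$ is a linear map $\tau : I
\to A / I$. By extending $\varphi \in H$ to a local section of the
bundle of kernels and differentiating, we obtain $\dot\varphi \in
\Hom (V, A)$ such that
\begin{equation} \label{eq derivative}
M_{T'} (\varphi) + M_T (\dot\varphi) = 0 \qquad \text{and} \qquad
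\dot\varphi \equiv \tau \varphi \pmod{I}.
\end{equation}

Let $H'$ be the space of those $\psi \in \Hom (B, V)$ which
annihilate $\Img M_T$ under the trace pairing, and let $J
\subseteq B$ be the intersection of their kernels. Then $H' \neq
0$, so $J \neq B$. By~\eqref{eq derivative}, $\sum_i \tr (\psi
\alpha_i \varphi T_i') = 0$ for all $\psi \in H'$, $\varphi \in H$
and $T'$. Hence $\psi \alpha_i \varphi = 0$, that is, $\alpha (I)
\subseteq J$. Consequently $I \neq 0, A$, and stability gives
\begin{equation} \label{eq stable}
\dim I < \dim \alpha (I) \leq \dim J.
\end{equation}
In particular, $\dim I + \codim J < n \leq 2 m$. Transposing
$\alpha$ and $T$ exchanges $\dim I$ and $\codim J$, so we may
assume that $\dim I < m$. Then Proposition~\ref{proposition
Kronecker} applies to the evaluation $H \otimes V \to I$.

Take $\varphi \in H^\circ$, $v \in \Ker \varphi$, $\lambda \in
V^*$ and an index $i$. Let $T_i' := \lambda (-) v$, and let the
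other components of $T'$ be zero. Then $M_{T'} (\varphi) = 0$, so
$\dot\varphi \in H$ and $\tau \varphi = 0$ by~\eqref{eq
derivative}. As $\varphi$ maps $V$ onto $I$, we get $\tau = 0$.
Now~\eqref{eq derivative}, applied to an arbitrary $\varphi' \in
H$, shows that
\[
\lambda (-) \, \alpha_i \varphi' (v) = M_{T'} (\varphi') \in M_T
(\Hom (V, I)).
\]
By Proposition~\ref{proposition Kronecker} the vectors $v$ span
$V$, hence the vectors $\varphi' (v)$ span $I$. It follows that
$M_T$ maps $\Hom (V, I)$ onto $\Hom (V, \alpha (I))$. This
contradicts~\eqref{eq stable}.
\end{proof}

The passage to arbitrary algebras is standard (compare~\cite{DM}).
Let $\Gamma$ be a basic finite dimensional algebra with
indecomposable projective modules $P_x$, and let $\theta$ assign
an integer to each $x$. We put
\[
P_0 := \bigoplus_{\theta (x) > 0} P_x^{\theta (x)} \qquad
\text{and} \qquad P_1 := \bigoplus_{\theta (x) < 0} P_x^{-\theta
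(x)},
\]
and $\theta (M) := \dim \Hom (P_0, M) - \dim \Hom (P_1, M)$ for a
finite dimensional module $M$. Following King~\cite{King}, we call
$M$ $\theta$-semistable if $\theta (M) = 0$ and $\theta (M') \leq
0$ for each submodule $M'$. Each $f : P_1^m \to P_0^m$ defines a
semi-invariant $\det \Hom (f, -)$ of weight $m \theta$ on the
variety of modules with the dimension vector of $M$.

\begin{corollary}
Let $M$ be a $\theta$-semistable module, and let $m$ be a positive
integer with $2 m \geq \dim \Hom (P_0, M)$. Then $\det \Hom (f, M)
\neq 0$ for a general $f : P_1^m \to P_0^m$.
\end{corollary}

\begin{proof}
Let $f_1$, \ldots, $f_l$ be a basis of $\Hom (P_1, P_0)$, and put
$\alpha_i := \Hom (f_i, M)$. Given $A' \subseteq \Hom (P_0, M)$,
let $M'$ be the sum of the images of the elements of $A'$. Since
$P_1$ is projective, $\alpha (A') = \Hom (P_1, M')$. Hence
\[
\dim A' \leq \dim \Hom (P_0, M') \leq \dim \Hom (P_1, M') = \dim
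\alpha (A').
\]
Thus $\alpha$ is semistable and Theorem~\ref{theorem matrices}
applies.
\end{proof}

\section{Preliminary results} \label{section preliminary}

We return to the curve $X$ and to the notation $n$, $\Lambda$,
$m$, $R$ and $\calV$ of Section~\ref{section bundles}. We fix a
bundle $E$ of rank $r$. In this section $V$ is a general bundle of
rank $n$ and determinant $\Lambda$, and we put
\[
H := \Hom (V, E) \qquad \text{and} \qquad I := E_V.
\]

First we arrange these objects in families. On a non-empty
$\GL_N$-stable open subset $R^\circ$ of $R$ the dimension of $H$
is constant. Since $R$ is reduced, the spaces $H$ form an
equivariant vector bundle $\calH$ of weight $-1$ on $R^\circ$. We
use the same letters for the pull-backs of $\calH$ and $E$ to
$R^\circ \times X$.

Let $\calI \subseteq E$ be the saturation of the image of the
evaluation $\calH \otimes \calV \to E$. The sheaf $E / \calI$ is
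torsion free, hence locally free outside a closed subset of
codimension at least $2$. Such a subset does not dominate
$R^\circ$. After shrinking $R^\circ$ we may therefore assume that
$\calI$ is a subbundle, and that the evaluation $\calH \otimes
\calV \to \calI$ is surjective at some point of each curve $\{ s
\} \times X$. Then the restriction of $\calI$ to this curve is
$I$. The bundle $\calI$ is equivariant of weight $0$.

The next lemma records the consequences of deforming $V$. We
regard the elements of $H$ as homomorphisms $V \to I$.

\begin{lemma} \label{lemma deformation}
Let $\varepsilon \in \Ext^1 (V, V)$ be traceless.
\begin{enumerate}

\item \label{point deformation1}
For each $\varphi \in H$, the image of $\varphi \circ \varepsilon$
in $\Ext^1 (V, E)$ is zero.

\item \label{point deformation2}
Assume that $\varphi \circ \varepsilon = 0$ in $\Ext^1 (V, I)$ for
some $\varphi \in H$ which is generically surjective onto $I$.
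Then $\varphi' \circ \varepsilon = 0$ in $\Ext^1 (V, I)$ for each
$\varphi' \in H$.

\end{enumerate}
\end{lemma}

\begin{proof}
By (R3), $\varepsilon$ comes from a tangent vector to $R^\circ$.
We restrict $\calV$ and $\calI$ to the corresponding $\Bbbk [t] /
(t^2)$-point and regard the results as $\calO_X$-modules. This
gives exact sequences
\[
0 \to V \to \tilde V \to V \to 0 \qquad \text{and} \qquad 0 \to I
\to \tilde I \to I \to 0.
\]
The class of the first one is $\varepsilon$. We denote the class
of the second one by $\zeta$. Here $\tilde I$ is a subbundle of $E
\oplus t E$, which meets $t E$ in $t I$ and projects onto $I$.

Since $\calH$ is locally free, each $\varphi \in H$ lifts to a
$\Bbbk [t] / (t^2)$-linear map $\tilde V \to \tilde I$. Hence
\begin{equation} \label{eq lift}
\varphi \circ \varepsilon = \zeta \circ \varphi \qquad \text{in
$\Ext^1 (V, I)$}.
\end{equation}
The inclusion $\tilde I \subseteq E \oplus t E$ shows that the
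image of $\zeta$ in $\Ext^1 (I, E)$ is zero. This gives~(1).

In the situation of (2) we have $\zeta \circ \varphi = 0$. Thus
there is $\varphi_1 \in \Hom (V, E)$ such that $\varphi + t
\varphi_1$ maps $V$ into $\tilde I$. By the definition of $I$, the
image of $t \varphi_1$ lies in $t I \subseteq \tilde I$. Therefore
$\varphi (V) \oplus 0 \subseteq \tilde I$. Now $\tilde I$ is a
subbundle and $I$ is the saturation of $\varphi (V)$, so $I \oplus
0 \subseteq \tilde I$. This means that $\zeta = 0$, and the claim
follows from~\eqref{eq lift}.
\end{proof}

The first part of the lemma limits the size of $E_V$ and $E /
E^V$.

\begin{lemma} \label{lemma Petri}
If $r < m n$, then $E_V \subseteq E^V$.
\end{lemma}

\begin{proof}
Put $H' := \Hom (E, V \otimes \omega)$. By Serre duality these
spaces have constant dimension on $R^\circ$, so they form an
equivariant bundle $\calH'$ of weight $1$. Let $\varphi \in H$ and
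$\psi \in H'$. Lemma~\ref{lemma deformation}\eqref{point
deformation1} gives $(\varepsilon, \psi \circ \varphi) = 0$ for
each traceless $\varepsilon$. By~\eqref{eq traceless},
\[
\psi \circ \varphi = \eta (\psi, \varphi) \cdot \Id_V
\]
for a bilinear map $\eta : H' \times H \to H^0 (X, \omega)$. We
have to show that $\eta = 0$.

Let $x$ be a general point of $X$. The rank of the bilinear form
$\eta_x : H' \times H \to \omega_x$ is the rank of the equivariant
map
\[
\calH \to (\calH')^* \otimes \calV^* \otimes \calV \otimes \omega
\]
on $R^\circ \times X$ given by composition. The image of this map
is a generic bundle of weight $-1$, so the rank is divisible by
$m$ according to Lemma~\ref{lemma weight}. If it is not zero, then
we can choose $\varphi_1, \ldots, \varphi_m \in H$ and $\psi_1,
\ldots, \psi_m \in H'$ such that the matrix $(\eta_x (\psi_i,
\varphi_j))$ is invertible. The resulting composition
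\[
V_x^m \to E_x \to (V \otimes \omega)_x^m
\]
is bijective, so $r \geq m n$, which we have excluded. Hence
$\eta_x = 0$ for general $x$, and $\eta = 0$.
\end{proof}

We now combine the second part of Lemma~\ref{lemma deformation}
with the result on Kronecker quivers.

\begin{proposition} \label{proposition vanishing}
If $\rk E_V < m$, then $\Ext^1 (V, E_V) = 0$.
\end{proposition}

\begin{proof}
By Serre duality it suffices to show that each $\psi : I \to V
\otimes \omega$ is zero. We apply Proposition~\ref{proposition
Kronecker} to the evaluation $\calH \otimes \calV \to \calI$ on
the $m$-base $R \times X$. Since $V$ is general, its conclusions
hold for the map $H \otimes V_x \to I_x$ at a general point $x$ of
$X$. Fix such a point and identify $\omega_x$ with $\Bbbk$. It is
enough to prove that $\psi_x = 0$.

Fix $\varphi' \in H$ and put $u := \psi \circ \varphi' : V \to V
\otimes \omega$. Let $\varphi \in H^\circ$, so that $\varphi_x :
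V_x \to I_x$ is surjective. Then $\varphi$ is generically
surjective onto $I$. Let $\iota : K \to V$ be its kernel, and note
that $K_x = \Ker \varphi_x$.

Take $\varepsilon \in \Ext^1 (V, K)$ such that $\iota \circ
\varepsilon$ is traceless. Since $\varphi \circ \iota \circ
\varepsilon = 0$, Lemma~\ref{lemma deformation}\eqref{point
deformation2} gives $\varphi' \circ \iota \circ \varepsilon = 0$
in $\Ext^1 (V, I)$. Consequently,
\[
(\varepsilon, u \circ \iota) = (\varphi' \circ \iota \circ
\varepsilon, \psi) = 0.
\]
By~\eqref{eq traceless}, the elements $\varepsilon$ under
consideration form the annihilator of the subspace $H^0 (X,
\omega) \cdot \iota$ of $\Hom (K, V \otimes \omega)$. Hence $u
\circ \iota = \eta \cdot \iota$ for some $\eta \in H^0 (X,
\omega)$. In particular, $\Ker \varphi_x$ is contained in an
eigenspace of $u_x$.

There are finitely many eigenspaces, and containing $\Ker
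\varphi_x$ in a given one is a closed condition on $\varphi \in
H^\circ$. As $H^\circ$ is irreducible, a single eigenspace
contains all these kernels. By Proposition~\ref{proposition
Kronecker}\eqref{point Kronecker2} this eigenspace is $V_x$, so
$u_x$ is a scalar. On the other hand, $u_x$ factors through $I_x$
and $\dim I_x < m \leq n$. Thus $u_x = 0$.

We have shown that $\psi_x \circ \varphi_x' = 0$ for each
$\varphi' \in H$. The images of the maps $\varphi_x'$ span $I_x$,
hence $\psi_x = 0$.
\end{proof}

\section{The main result} \label{section result}

We are ready to show that the inequality~\eqref{eq lower} becomes
an equality for a general bundle whose rank and degree are
divisible enough.

\begin{theorem} \label{theorem hom}
Let $E$ be a vector bundle of rank $r$ on a smooth projective
curve $X$. Let $n$ be a positive integer, $\Lambda$ a line bundle
on $X$, and $m$ a common divisor of $n$ and $\deg \Lambda$ such
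that $m \geq 2$ and $m > r / 2$. If $V$ is a general bundle of
rank $n$ and determinant $\Lambda$, then
\[
\dim \Hom (V, E) = \max \{ \langle V, E' \rangle : \text{$E'$ is a
subbundle of $E$} \}.
\]
\end{theorem}

\begin{proof}
By~\eqref{eq lower} it suffices to find a subbundle $E'$ with
$\langle V, E' \rangle = \dim \Hom (V, E)$. We have $r < 2 m \leq
m n$, so Lemma~\ref{lemma Petri} gives
\[
\rk E_V + \rk (E / E^V) \leq r < 2 m.
\]
Hence one of the two ranks is smaller than $m$.

If $\rk E_V < m$, then Proposition~\ref{proposition vanishing}
and~\eqref{eq same} imply that $\langle V, E_V \rangle = \dim \Hom
(V, E)$.

Now assume that $\rk (E / E^V) < m$. The bundle $V^\dagger$ is a
general bundle of rank $n$ and determinant $\Lambda^{-1} \otimes
\omega^{-n}$, and $m$ divides its degree. We apply
Proposition~\ref{proposition vanishing} to $V^\dagger$ and
$E^\vee$. In view of~\eqref{eq dual} we get $\Ext^1 (V^\dagger, (E
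/ E^V)^\vee) = 0$. By Serre duality this means that $\Hom (V, E /
E^V) = 0$. Together with~\eqref{eq same} this gives $\langle V, E
/ E^V \rangle = - \dim \Ext^1 (V, E)$. Therefore
\[
\langle V, E^V \rangle = \langle V, E \rangle + \dim \Ext^1 (V, E)
= \dim \Hom (V, E). \qedhere
\]
\end{proof}

From now on $g \geq 2$, and we use the notation of
Section~\ref{section theta}. As a first consequence we obtain an
effective form of the semistability criterion of Faltings.

\begin{corollary} \label{corollary Faltings}
Let $E$ be a bundle of rank $r$ and degree $d$, and assume that $m
\geq 2$ and $m > r / 2$. Let $V$ be a general bundle of level $m$
with any prescribed determinant of the appropriate degree. Then
$E$ is semistable if and only if $\Hom (V, E) = 0$.
\end{corollary}

\begin{proof}
By~\eqref{eq slope}, $E$ is semistable if and only if $\langle V,
E' \rangle \leq 0$ for each subbundle $E'$. Since $m$ divides $\rk
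V$ and $\deg V$, the claim follows from Theorem~\ref{theorem hom}.
\end{proof}

Our answer to the question from the introduction is the following.

\begin{theorem} \label{theorem main}
Let $X$ be a smooth projective curve of genus at least $2$, let $r
\geq 1$, and let $d$ be an integer. If
\[
m \geq 2 \qquad \text{and} \qquad m > \frac{r}{2},
\]
then $\Theta^m$ is base point free on $\UU_X (r, d)$, and
$\calL^m$ is base point free on $\SU_X (r, \Lambda)$ for each line
bundle $\Lambda$ of degree $d$. Both line bundles are generated by
the determinantal sections $c^V$.

In particular, Popa's conjectures hold: $\calL^m$ is base point
free on $\SU_X (r, \calO_X)$ for $m \geq r - 1$, and $\Theta^m$ is
base point free on $\UU_X (r, 0)$ for $m \geq r + 1$.
\end{theorem}

\begin{proof}
The claim for $\Theta^m$ follows from Corollary~\ref{corollary
Faltings} and Lemma~\ref{lemma free}. The claim for $\calL^m$
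follows by restriction.

Each $m \geq r + 1$ satisfies our assumptions, and so does each $m
\geq r - 1$ if $r \geq 3$. The space $\SU_X (1, \calO_X)$ is a
point. The only remaining case is $r = 2$ and $m = 1$. It is a
theorem of Raynaud~\cite{Raynaud}, who proved that $\Hom (V, E) =
0$ whenever $E$ is semistable of rank $2$ and degree $0$ and $V$
is a general line bundle of degree $1 - g$.
\end{proof}

We do not claim that the bounds are optimal for large $r$ and $n$.
In Theorem~\ref{theorem matrices} the bound is sharp for $n = 3$,
as the skew-symmetric matrices show, while the lower bound
obtained in~\cite{DM} has order $\sqrt{n}$.

\end{document}
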